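# Squashed entanglement with Gaussian states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Squashed entanglement is an infimum over all quantum extensions of a state, with no bound on their dimension. We prove that for every Gaussian state of finitely many modes the infimum can be restricted to Gaussian extensions, as conjectured by De Palma. The same holds for a general class of combinations of conditional entropies with quantum side information. We express the common value as a minimum over matrix-valued measures on an interval, and we solve this problem in two cases. One gives the squashed entanglement of the pure-loss channel and the quantum-limited amplifier at every input energy. The other gives, at unlimited energy, that of all thermal attenuators, noisy amplifiers and classical noise channels. For a channel adding $\bar n_0\le1$ noise photons the value is $-\ln\sin(\pi\bar n_0/2)$.

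## 1 Introduction

A Gaussian state is fixed by finitely many numbers, but its entanglement measures involve optimizations over arbitrary non-Gaussian objects. When Wang, Hiroshima, Tomita and Hayashi reviewed the subject [1], the entanglement of formation had been found for symmetric two-mode states [2]. They listed as open the evaluation of entanglement measures for general Gaussian states, the additivity of the entanglement of formation, and the optimality of Gaussian signals for Gaussian channels. The questions on formation and on classical capacity were settled in 2026, first for two-mode states and one-mode channels [3,4], and then for any number of modes by Gao and Adesso [5].

In those problems one optimizes over ensembles, so the auxiliary system is a classical label. Here we treat the case of an arbitrary *quantum* auxiliary system. The main example is the squashed entanglement [6,7],
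$$E_{sq}(\rho_{AB})=\tfrac12\inf_{\omega}\big[S(A|E)+S(B|E)-S(AB|E)\big]_\omega ,\tag{1}$$
where $\omega_{ABE}$ runs over all extensions of $\rho_{AB}$. It is additive and monogamous, and its channel version bounds the two-way quantum and secret-key capacities [8].

For Gaussian channels, upper bounds have been obtained from particular extensions built with beam-splitters [8–11]. The closest earlier work is that of De Palma [12], later extended to bounds for multimode extreme channels [13]. He found the exact value for the quantum-limited attenuator and amplifier at unlimited energy, and left the noisy channels open. He also made two conjectures: that Gaussian extensions are optimal for every Gaussian state, and that the beam-splitter bound is exact for the finite-energy states produced by the quantum-limited channels. To our knowledge these three questions have remained open. We answer them in Theorems 1–4.

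Several ingredients have precedents. Mixing independent copies and using superadditivity is a familiar route to Gaussian optimality [14,15]. Flowing towards a Gaussian state that satisfies a first-order optimality condition is a classical technique [16], and heat flows with quantum memory were developed in [17]. Our repeated conditioning on weak copies of a system resembles stochastic localization [18]. The use of Schur complements, matrix means and geodesic convexity for log-determinants follows [19]. The new steps are a description of quantum side information by a matrix function on $[-1,1]$, and an entropy expansion that is uniform over all such side information.

The paper is organized in the following way. Section 2 introduces the matrix functions, and Section 3 proves the optimality of Gaussian extensions. Sections 4 and 5 evaluate the result for two-mode states and for channels.

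### 1.1 Gaussian states and conditional entropy

We use the conventions of [1]. A system $Z$ of $n$ modes has quadratures with $[R_j,R_k]=iJ_{jk}$. The vacuum has covariance matrix $I$, and every covariance matrix obeys $\gamma+iJ\ge0$. Gaussian states are taken to be centered. Such a state is faithful when $\gamma+iJ>0$. Logarithms are natural.

A *subsystem* $Y$ of $n_Y$ modes is given by quadratures $LR$, with $L$ real and $LJL^T=J_Y$. For a matrix $G$ we write $G_Y=LGL^T$.

A symplectic eigenvalue $\nu$ contributes $g(\frac{\nu-1}2)$ to the entropy, where $g(x)=(x+1)\ln(x+1)-x\ln x$. It contributes a factor $\nu^2-t^2$ to $\det(\gamma+itJ)$. Integrating the logarithm of this factor shows that a Gaussian state has entropy
$$S=n(1-\ln2)+\frac14\int_{-1}^1\ln\det(\gamma+itJ)\,dt.\tag{2}$$

For $S(Y)<\infty$ and any separable Hilbert space $E$, put $S(Y|E)=S(Y)-I(Y:E)$. We use three known facts.

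* **(T1)** $S(Y|E)$ is concave, is additive on products, obeys the chain rule, and does not decrease when a channel acts on $E$. For a pure state of $YEF$ we have $S(Y|E)=-S(Y|F)$ [20].
* **(T2)** Under a bound on the mean photon number of $Y$, $S(Y|E)$ is uniformly continuous in trace norm, with a modulus independent of $E$ [21].
* **(T3)** Let a truncation channel keep the first $d$ basis vectors of a system and send the rest to a flag state. The relative entropy $D$ of two truncated states converges to the original one as $d\to\infty$. This follows from monotonicity and lower semicontinuity of $D$, and it also holds when only one tensor factor is truncated.

## 2 Matrix functions of extensions

In this section we attach a matrix function to an extension of a Gaussian state. For a Gaussian extension this function determines all conditional entropies. For a general extension it records the second moments that Section 3 will need.

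### 2.1 Gaussian extensions

*Definition 1.–* $\mathcal G(\gamma)$ is the set of functions
$$G(t)=\gamma+itJ-\int\frac{dM(\lambda)}{1+\lambda t},\qquad -1\le t\le1.\tag{3}$$
Here $M$ is a measure on $(-1,1)$ with positive semidefinite $2n\times2n$ values, such that $dM(-\lambda)=\overline{dM(\lambda)}$ and
$$\int\frac{dM(\lambda)}{1+\lambda}\le\gamma+iJ.\tag{4}$$
The subset $\mathcal G_0(\gamma)$ consists of the functions for which $M$ has finite support not containing $0$.

We have $G(-t)=\overline{G(t)}$, so Eq. (4) says that $G(\pm1)\ge0$. Since $G$ is concave, it is positive semidefinite on the whole interval. Put
$$S_Y(G)=n_Y(1-\ln2)+\frac14\int_{-1}^1\ln\det G_Y(t)\,dt.\tag{5}$$

*Lemma 1.–*

(a) Every $G\in\mathcal G(\gamma)$ satisfies
$$\frac{1-|t|}{4\|\gamma\|}\,I\le G(t)\le2\|\gamma\|\,I.\tag{6}$$

(b) Under pointwise convergence on $(-1,1)$, the set $\mathcal G(\gamma)$ is sequentially compact, $\mathcal G_0(\gamma)$ is dense in it, and each $S_Y$ is continuous.

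(c) $\mathcal G_0(\gamma)$ is exactly the set of Schur complements
$$G_\sigma(t)=\gamma+itJ-C(\gamma_F+itJ_F)^{-1}C^T\tag{7}$$
of finite-mode Gaussian extensions $\sigma_{ZF}$ with covariance matrix $\begin{pmatrix}\gamma&C\\C^T&\gamma_F\end{pmatrix}$. One may take $\sigma_F$ faithful, and $S(Y|F)_\sigma=S_Y(G_\sigma)$.

(d) Let $G_0\in\mathcal G(\gamma_0)$, $G_1\in\mathcal G(\gamma_1)$ and $0\le r\le1$. Then the arithmetic mean $(1-r)G_0+rG_1$ and the harmonic mean $[(1-r)G_0^{-1}+rG_1^{-1}]^{-1}$ belong to $\mathcal G((1-r)\gamma_0+r\gamma_1)$.

*Proof.* (a) The upper bound follows from $G\le\gamma+itJ\le2\gamma$. Concavity gives $G(t)\ge(1-|t|)G(0)$ and $G(0)\pm G'(0)\ge0$, where $G'(0)=iJ+\int\lambda\,dM$.

The matrix $G(0)$ is real. Take a real unit vector $\xi$, and put $\xi'=J^T\xi$ and $q=\xi^TG(0)\xi$. The measure $\xi^TdM\,\xi$ is even, so $\xi^TG(1)\xi\ge0$ implies $\int\lambda^2\,\xi^TdM\,\xi\le q$. Also $\int dM\le\gamma$. Two applications of the Cauchy–Schwarz inequality give
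$$1=|\xi^TJ\xi'|\le|\xi^TG'(0)\xi'|+\Big|\int\lambda\,\xi^TdM\,\xi'\Big|\le2\sqrt{q\|\gamma\|}.$$

(b) Averaging Eq. (4) with its conjugate gives $\int dM/(1-\lambda^2)\le\gamma$. The measures are therefore bounded and tight in $(-1,1)$, and their weak limits still satisfy Eq. (4). This proves compactness. Continuity follows from Eq. (6) and dominated convergence.

For density, regard half of the atom at $0$ as lying on each side of the origin. Divide $[0,1)$ into $k$ equal cells and move each $\lambda$ to the midpoint $\lambda_k$ of its cell. Multiply its weight by $\min\{\frac{1+\lambda_k}{1+\lambda},\frac{1-\lambda_k}{1-\lambda}\}$, and treat the negative side symmetrically. The left side of Eq. (4) does not increase, and the functions converge pointwise as $k\to\infty$.

(c) Bring $\gamma_F$ to Williamson form. Let $e=(1,-i)^T/\sqrt2$, so that $iJe=e$ for one mode. A mode with eigenvalue $\nu$ and coupling block $C_l$ subtracts the term
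$$\frac{ww^\dagger}{\nu+t}+\frac{\bar w\bar w^\dagger}{\nu-t},\qquad w=C_le,$$
in Eq. (7). If $\nu=1$, the mode is pure and uncorrelated, and can be dropped. Otherwise it gives a conjugate pair of atoms at $\pm1/\nu$. The vector $w\in\mathbb C^{2n}$ is arbitrary, and the extension is physical exactly when $G_\sigma(1)\ge0$. The entropy formula follows from Eq. (2) and Schur's determinant identity.

(d) The claim on the arithmetic mean is clear. For the harmonic mean, (b) lets us assume that $G_0$ and $G_1$ come from Gaussian extensions on $Z_0F_0$ and $Z_1F_1$. Mix $Z_0$ and $Z_1$ on beam-splitters with one output $\sqrt{1-r}\,Z_0+\sqrt r\,Z_1$, and regard all other modes as extending this output. The inverse of a Schur complement is the corresponding block of the inverse matrix. Before the mixing, the $Z_0Z_1$ block of the inverse is $G_0^{-1}\oplus G_1^{-1}$. After it, the block of the chosen output is $(1-r)G_0^{-1}+rG_1^{-1}$. Now apply (c). $\Box$

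### 2.2 General extensions

For a state $\omega$ and $|t|\le1$, define the positive semidefinite form
$$\langle O,O'\rangle_t=(1+t)\,\mathrm{Tr}\,\omega O^\dagger O'+(1-t)\,\mathrm{Tr}\,\omega O'O^\dagger .\tag{8}$$
On the quadratures it gives $\langle R_j,R_k\rangle_t=(\gamma+itJ)_{jk}$.

Let $\omega_{ZE}$ extend the Gaussian state with covariance matrix $\gamma$. Assume that $E$ is finite-dimensional, with $\omega_E=\sum_ap_a|a\rangle\langle a|$ and all $p_a>0$. Define vectors $m^{ab}\in\mathbb C^{2n}$ by $m^{ab}_k=\langle a|\mathrm{Tr}_Z(R_k\omega)|b\rangle$, and put
$$G_\omega(t)=\gamma+itJ-\sum_{a,b}\frac{4\,m^{ab}m^{ab\dagger}}{(1+t)p_a+(1-t)p_b}.\tag{9}$$
This is the Schur complement in the Gram matrix of the $R_k$ and the mutually orthogonal operators $|b\rangle\langle a|$, so it is positive semidefinite. Its atoms lie at $(p_a-p_b)/(p_a+p_b)$, and $m^{ba}=\overline{m^{ab}}$. Hence $G_\omega\in\mathcal G(\gamma)$.

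## 3 Optimality of Gaussian extensions

Fix subsystems $Y_1,\dots,Y_l$ of $Z$, which may overlap, weights $a_1,\dots,a_l\ge0$, and a real number $a_0$. Define
$$\mathcal F(Z|E)=\sum_{j=1}^l a_jS(Y_j|E)-a_0S(Z|E),\qquad \mathcal F(G)=\sum_{j=1}^l a_jS_{Y_j}(G)-a_0S_Z(G).\tag{10}$$

*Theorem 1.–* Let $\rho$ be a Gaussian state with covariance matrix $\gamma$. Then
$$\inf_\omega\mathcal F(Z|E)_\omega=\inf_\sigma\mathcal F(Z|F)_\sigma=\min_{G\in\mathcal G(\gamma)}\mathcal F(G),\tag{11}$$
where $\omega$ runs over all extensions of $\rho$, and $\sigma$ over its finite-mode Gaussian extensions. In particular, for $Z=AB$,
$$E_{sq}(\rho)=\frac18\min_{G\in\mathcal G(\gamma)}\int_{-1}^1\ln\frac{\det G_A(t)\det G_B(t)}{\det G(t)}\,dt.\tag{12}$$

The proof rests on two lemmas. The first expands a relative entropy uniformly over all channels. The second shows that a weak admixture of an arbitrary extension acts, to leading order, only through $G_\omega$.

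### 3.1 A uniform expansion of the relative entropy

Let $\beta$ be a state with eigenvalues $p_i$, and let $\delta$ be a Hermitian operator on its support. The Kubo–Mori–Bogoljubov norm [22] is
$$\|\delta\|_\beta^2=\sum_{i,j}|\delta_{ij}|^2\,\frac{\ln p_i-\ln p_j}{p_i-p_j}=\int_{-1}^1\sup_O\big[2\,\mathrm{Re}\,\mathrm{Tr}\,\delta O-\langle O,O\rangle_t\big]\,dt,\tag{13}$$
where $O$ is bounded and the form (8) is taken in the state $\beta$. The second expression and the Kadison–Schwarz inequality show that channels contract this norm. The same expression shows that $\beta'\ge\kappa\beta$ implies $\|\delta\|^2_{\beta'}\le\kappa^{-1}\|\delta\|_\beta^2$. In finite dimension, Taylor's formula gives
$$D(\beta+\delta\|\beta)=\int_0^1(1-s)\,\|\delta\|^2_{\beta+s\delta}\,ds\le\|\delta\|_\beta^2\tag{14}$$
whenever $\beta+\delta$ is a state. The inequality uses $\beta+s\delta\ge(1-s)\beta$.

*Lemma 2.–* Let $\alpha_\theta$ be Gaussian states whose covariance matrix is smooth in $\theta$, with $\alpha_0$ faithful. Let $\dot\alpha$ be the derivative at $\theta=0$. Then, as $\theta\downarrow0$,
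$$D(\mathcal N\alpha_\theta\|\mathcal N\alpha_0)=\tfrac12\theta^2\|\mathcal N\dot\alpha\|^2_{\mathcal N\alpha_0}+o(\theta^2)$$
uniformly over all channels $\mathcal N$.

*Proof.* Firstly, we show that
$$\|\dot\alpha\|_{\alpha_0}<\infty,\qquad\|\alpha_\theta-\alpha_0-\theta\dot\alpha\|_{\alpha_0}=O(\theta^2).\tag{15}$$
The logarithmic mean is at least the geometric mean. So $\|\delta\|_{\alpha_0}$ is at most the Hilbert–Schmidt norm of $\alpha_0^{-1/4}\delta\alpha_0^{-1/4}$, which also dominates the trace norm of $\delta$.

After a Gaussian unitary, $\alpha_0$ is a product of thermal states with Boltzmann ratios $0<x_l<1$. The Bargmann kernel of $\alpha_\theta$ is a constant times the exponential of a quadratic form in $(z,w)$, with all coefficients smooth in $\theta$. The two factors $\alpha_0^{-1/4}$ rescale $z_l$ and $w_l$ by $x_l^{-1/4}$. At $\theta=0$ the new kernel is proportional to $\exp\sum_l\sqrt{x_l}\,z_lw_l$.

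For small $\theta$, this kernel and its first two $\theta$-derivatives are thus bounded by a multiple of $e^{q(|z|^2+|w|^2)/2}$ with $q<1$. The Hilbert–Schmidt norm is the $L^2$ norm of the kernel with weight $e^{-|z|^2-|w|^2}$, and Eq. (15) follows.

Secondly, we reduce to finite dimension by truncating the output in the eigenbasis of $\mathcal N\alpha_0$. The relative entropy converges by (T3). The norm converges by contractivity and the sum in Eq. (13). It therefore suffices to find a uniform bound when $\beta=\mathcal N\alpha_0$ is a positive definite finite matrix.

Fix $\epsilon>0$. Choose a traceless Hermitian $b$ and a constant $C$ with $\|\dot\alpha-b\|_{\alpha_0}\le\epsilon$ and $-C\alpha_0\le b\le C\alpha_0$. A large finite corner of $\dot\alpha$, corrected by a multiple of $\alpha_0$, will do. Put
$$\beta_s=\beta+s\,\mathcal Nb,\qquad\varphi=\mathcal N\alpha_\theta,\qquad r=\varphi-\beta_\theta .$$
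For small $\theta$ we have $\|r\|_\beta\le2\epsilon\theta$. For $0\le s\le\theta$, the norms at $\beta_s$ and at $\beta$ agree up to a factor $1+O(C\theta)$. Neither estimate depends on $\mathcal N$. Now
$$D(\varphi\|\beta)=D(\beta_\theta\|\beta)+D(\varphi\|\beta_\theta)+\mathrm{Tr}\,r(\ln\beta_\theta-\ln\beta).$$
By Eq. (14), up to factors $1+O(C\theta)$, the first term equals $\frac12\theta^2\|\mathcal Nb\|_\beta^2$ and the second is at most $4\epsilon^2\theta^2$. The derivative of $\mathrm{Tr}\,r\ln\beta_s$ is the inner product of $r$ and $\mathcal Nb$ associated with $\|\cdot\|_{\beta_s}$. So the third term has modulus at most $2\epsilon\theta^2\|\mathcal Nb\|_\beta$, up to the same factor.

Finally, $\|\mathcal Nb\|_\beta$ is within $\epsilon$ of $\|\mathcal N\dot\alpha\|_\beta$, which is at most $\|\dot\alpha\|_{\alpha_0}$. Letting $\theta\to0$ and then $\epsilon\to0$ proves the lemma. $\Box$

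### 3.2 Weak mixing with a Gaussian extension

A superscript $\eta>0$ will mean that $Z$ has undergone random Gaussian displacements adding $\eta I$ to its covariance matrix. This changes $G_\sigma$ into $G_\sigma+\eta$.

*Lemma 3.–* Fix $\eta>0$ and a Gaussian extension $\sigma_{Z'F}$ of $\rho$ with $\sigma_F$ faithful. Let $\omega_{ZE}$ be any extension of $\rho$ with finite-dimensional $E$. In the state $\sigma^\eta\otimes\omega^\eta$, form the beam-splitter output $U=Z'\cos\theta+Z\sin\theta$. Then every subsystem $Y$ of $U$ satisfies
$$S(Y|FE)=S_Y(G_\sigma+\eta)+\frac{\theta^2}4\int_{-1}^1\mathrm{tr}\big[(G_\sigma+\eta)_Y^{-1}(G_\omega-G_\sigma)_Y\big]dt+o(\theta^2),\tag{16}$$
uniformly in $\omega$ and in the dimension of $E$.

*Proof.* Put $X=YF$. Since $F$ and $E$ are independent,
$$S(Y|FE)=S(Y|F)-I(X:E).$$
The state of $X$ is Gaussian, and
$$S(Y|F)=S_Y\big(G_\sigma\cos^2\theta+(\gamma+itJ)\sin^2\theta+\eta\big).$$
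Its expansion is Eq. (16) with $\gamma+itJ$ in place of $G_\omega$.

To expand $I(X:E)$, take a Gaussian purification $\psi_{ZP}$ of $\rho$ with one mode of $P$ for each symplectic eigenvalue above $1$. Then $\psi_P$ is faithful, and $\omega=(\mathrm{id}\otimes\Lambda)\psi$ for some channel $\Lambda$ from $P$ to $E$. The state of $XE$ is therefore $\varphi_\theta=(\mathrm{id}\otimes\Lambda)\alpha_\theta$, where $\alpha_\theta$ is a Gaussian family on $XP$ that does not depend on $\omega$. The state $\alpha_0=\sigma_X^\eta\otimes\psi_P$ is faithful, because $G_\sigma(1)+\eta>0$.

We have $I(X:E)=D(\varphi_\theta\|\varphi_0)-D(\varphi_{\theta,X}\|\varphi_{0,X})$, and the marginal $\varphi_{\theta,X}$ is even in $\theta$. Lemma 2 thus gives $I(X:E)=\frac12\theta^2\|\dot\varphi\|^2_{\varphi_0}+o(\theta^2)$ uniformly.

Differentiating the characteristic function on $X$ shows that
$$\dot\varphi=\sum_{a,b}\partial_{w^{ab}}\sigma^\eta_X\otimes|a\rangle\langle b|,\qquad w^{ab}=(Lm^{ab},0).$$
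Here $\partial_w$ is the derivative with respect to a displacement $w$, extended complex-linearly. With $\Gamma$ the covariance matrix of $\sigma_X^\eta$, we claim that
$$\|\dot\varphi\|_{\varphi_0}^2=2\sum_{a,b}\int_{-1}^1\frac{w^{ab\dagger}(\Gamma+itJ)^{-1}w^{ab}}{(1+t)p_a+(1-t)p_b}\,dt.\tag{17}$$

Both sides are invariant under symplectic transformations, so we take $\Gamma$ in Williamson form. Consider one mode, with eigenvalue $\nu$ and photon number distribution $q_k=\frac2{\nu+1}(\frac{\nu-1}{\nu+1})^k$. With $w_\pm=(w_1\pm iw_2)/\sqrt2$, we have
$$\partial_w\sigma=\sum_k\sqrt{k+1}\,(q_k-q_{k+1})\big(w_+|k+1\rangle\langle k|+w_-|k\rangle\langle k+1|\big),$$
$$w^\dagger(\nu+itJ)^{-1}w=\frac{|w_+|^2}{\nu+t}+\frac{|w_-|^2}{\nu-t}.$$
Different modes, signs and pairs $(a,b)$ occupy different matrix entries of $\dot\varphi$. Since $\sum_k(k+1)q_k=(\nu+1)/2$, the $w_+$ term contributes to the sum in Eq. (13) the amount
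$$2|w_+|^2\,\frac{\ln[(\nu+1)p_b]-\ln[(\nu-1)p_a]}{(\nu+1)p_b-(\nu-1)p_a}=\int_{-1}^1\frac{2|w_+|^2\,dt}{(\nu+t)[(1+t)p_a+(1-t)p_b]}.$$
The $w_-$ term is obtained by exchanging $a$ with $b$ and $t$ with $-t$. This proves Eq. (17).

The $Y$ block of $(\Gamma+itJ)^{-1}$ is the inverse of $(G_\sigma+\eta)_Y$. By Eq. (9), therefore,
$$I(X:E)=\frac{\theta^2}4\int_{-1}^1\mathrm{tr}\big[(G_\sigma+\eta)_Y^{-1}(\gamma+itJ-G_\omega)_Y\big]dt+o(\theta^2).$$
Subtracting this from $S(Y|F)$ gives Eq. (16). $\Box$

### 3.3 A cascade of beam-splitters

*Proof of Theorem 1.* For $\eta\ge0$ let $m_\eta=\inf_{G\in\mathcal G(\gamma)}\mathcal F(G+\eta)$. By Lemma 1, the last two expressions in Eq. (11) equal $m_0$, and the minimum is attained. It remains to show that $\mathcal F(Z|E)_\omega\ge m_0$ for every extension $\omega$.

As $\eta\to0$, Eq. (6) gives $m_\eta\to m_0$, and (T2) gives $\mathcal F(Z|E)_{\omega^\eta}\to\mathcal F(Z|E)_\omega$. So we fix $\eta>0$ and prove that $\mathcal F(Z|E)_{\omega^\eta}\ge m_\eta$.

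For two copies $U,W$ of $Z$, define $\mathcal F(UW|E)$ by taking both copies of each subsystem in Eq. (10). This quantity is additive on products and is unchanged when $U$ and $W$ are mixed on identical beam-splitters. Because $a_j\ge0$ for $j\ge1$, (T1) gives
$$\mathcal F(UW|E)\ge\mathcal F(U|E)+\mathcal F(W|UE).\tag{18}$$

*Step 1: one weak beam-splitter.* Let $0<\delta<1$, and choose a Gaussian extension $\sigma$ with $\sigma_F$ faithful and $\mathcal F(G_\sigma+\eta)\le m_\eta+\delta^2$. For $G\in\mathcal G(\gamma)$ put
$$h(s)=\mathcal F\big((1-s)G_\sigma+sG+\eta\big),\qquad0\le s\le1.$$
By Eq. (6), $|h''|$ has a bound independent of $\sigma$ and $G$. Since $h(\delta)\ge m_\eta\ge h(0)-\delta^2$, we get $h'(0)\ge-C_\eta\delta$, with $C_\eta$ independent of $\sigma$, $G$ and $\delta$.

For $G=G_\omega$, Lemma 3 says that $\mathcal F(U|FE)=h(0)+\theta^2h'(0)+o(\theta^2)$. Thus
$$\mathcal F(U|FE)\ge\mathcal F(G_\sigma+\eta)-\theta^2\,[C_\eta\delta+o(1)].\tag{19}$$
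The term $o(1)$ depends on $\sigma$ and $\eta$, but not on the extension that is mixed in. By (T3), Eq. (19) therefore holds for infinite-dimensional $E$ as well.

*Step 2: iteration.* Prepare $W_0E$ in the state $\omega^\eta$, and $Z_1F_1,\dots,Z_NF_N$ in independent copies of $\sigma^\eta$. Form successively
$$U_k=Z_k\cos\theta+W_{k-1}\sin\theta,\qquad W_k=W_{k-1}\cos\theta-Z_k\sin\theta,$$
and let $E_k=EF_1U_1\cdots F_kU_k$.

A beam-splitter preserves $\rho\otimes\rho$ and commutes with equal noise on its two inputs. By induction, the state of $W_kE_k$ is $\omega_k^\eta$ for some extension $\omega_k$ of $\rho$. So Eq. (19) applies at every stage. By Eq. (18),
$$\mathcal F(W_{k-1}|E_{k-1})+\mathcal F(G_\sigma+\eta)=\mathcal F(U_kW_k|E_{k-1}F_k)\ge\mathcal F(U_k|E_{k-1}F_k)+\mathcal F(W_k|E_k).$$
Inserting Eq. (19) and summing over $k$, we find
$$\mathcal F(Z|E)_{\omega^\eta}\ge\mathcal F(W_N|E_N)-N\theta^2\,[C_\eta\delta+o(1)].\tag{20}$$

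*Step 3: the end of the cascade.* Put $q=\cos^N\theta$. Then $W_N=qW_0-\sqrt{1-q^2}\,Z_*$, where $Z_*$ is a normalized combination of $Z_1,\dots,Z_N$. Complete $Z_*$ to an orthogonal mixing of the $Z_k$, and apply the same mixing to the $F_k$. This leaves $(\sigma^\eta)^{\otimes N}$ invariant.

An orthogonal mixing of $U_1,\dots,U_N$ turns them into $U_*=\sqrt{1-q^2}\,W_0+qZ_*$ and the other $N-1$ combinations of the $Z_k$. Those combinations and their partners among the $F_k$ are independent of everything else. Hence
$$\mathcal F(W_N|E_N)=\mathcal F(W_N|U_*F_*E),$$
and the right side involves a single beam-splitter unitary $B_q$ acting on $\omega^\eta\otimes\sigma^\eta$. At $q=0$ it equals $\mathcal F(G_\sigma+\eta)\ge m_\eta$.

The states at $q$ and at $0$ differ in trace norm by at most $2\|(B_q-B_0)(\rho^\eta\otimes\rho^\eta)^{1/2}\|_2$. This bound tends to zero with $q$ and does not involve $\sigma$. The marginal on $W_N$ is always $\rho^\eta$. By (T2),
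$$\mathcal F(W_N|E_N)\ge m_\eta-\epsilon(q),$$
where $\epsilon(q)\to0$ as $q\to0$, independently of $\sigma$.

Now fix $q$ and $\sigma$ and let $N\to\infty$, so that $N\theta^2\to2\ln(1/q)$. Equation (20) becomes
$$\mathcal F(Z|E)_{\omega^\eta}\ge m_\eta-\epsilon(q)-2C_\eta\delta\ln(1/q).$$
Letting $\delta\to0$ and then $q\to0$ completes the proof. $\Box$

*Remark:* Theorem 1 also covers multipartite squashed entanglement, whether it is based on $\sum_jS(A_j|E)-S(Z|E)$ or on $\sum_jS(Z\setminus A_j|E)-(l-1)S(Z|E)$ for $l$ parties. The $Y_j$ may also be outputs of Gaussian channels, since their vacuum ancillas can be included in $Z$.

## 4 Squashed entanglement of two-mode states

In this section we first reduce Eq. (12) to $2\times2$ matrices. We then solve it for states with one pure normal mode, and find the least squashed entanglement compatible with a given EPR variance.

### 4.1 Reduction by phase symmetry

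Let $A$ and $B$ be single modes. On the plane spanned by $(e,0)$ and $(0,\bar e)$, the matrix $iJ$ acts as $\Sigma=\mathrm{diag}(1,-1)$. Let $V$ be the block of $\gamma$ on this plane.

We call $\gamma$ *phase-invariant* if it is block diagonal with respect to this plane and its conjugate. The standard form of [1] with $k_p=-k_x$ has this property, with $V=\begin{pmatrix}n_a&k_x\\k_x&n_b\end{pmatrix}$.

Let $\mathcal H(V)$ be the set of functions
$$H(t)=V+t\Sigma-\int\frac{dM(\lambda)}{1+\lambda t},\qquad H(\pm1)\ge0,\tag{21}$$
where $M$ is any positive semidefinite $2\times2$ measure on $(-1,1)$. For phase-invariant $\gamma$, the block diagonal elements of $\mathcal G(\gamma)$ are exactly the functions $H(t)\oplus\overline{H(-t)}$ with $H\in\mathcal H(V)$. Parts (a), (b) and (d) of Lemma 1 thus carry over to $\mathcal H(V)$. Put $\ell(H)=\ln(H_{11}H_{22}/\det H)$.

*Lemma 4.–* A two-mode Gaussian state satisfies
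$$E_{sq}(\rho)\ge\frac14\min_{H\in\mathcal H(V)}\int_{-1}^1\ell(H(t))\,dt,\tag{22}$$
with equality if $\gamma$ is phase-invariant.

*Proof.* The local rotation $T=J_A\oplus(-J_B)$ acts as $-i$ on the plane and as $i$ on its conjugate. Take $G\in\mathcal G(\gamma)$. The function $G'=TGT^T$ gives the same value in Eq. (12).

Let $G_+$ and $G_-$ be the arithmetic and harmonic means of $G$ and $G'$ with equal weights. Both commute with $T$, so by Lemma 1(d) both come from $\mathcal H(V)$. We have $\det G_+\det G_-=\det G\det G'$. For the $A$ blocks and the $B$ blocks the same relation holds with "$\le$", because a block of a harmonic mean is at most the harmonic mean of the blocks. So one of $G_\pm$ gives a value in Eq. (12) no larger than that of $G$.

For phase-invariant $\gamma$, every $H\in\mathcal H(V)$ is admissible in Eq. (12), which gives equality. $\Box$

### 4.2 States with one pure normal mode

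*Theorem 2.–* Let $\rho$ be obtained by two-mode squeezing of a thermal state and the vacuum, and let $\bar n_A,\bar n_B$ be its local mean photon numbers. Then
$$E_{sq}(\rho)=g\Big(\frac{\bar n_A+\bar n_B}2\Big)-g\Big(\frac{|\bar n_A-\bar n_B|}2\Big).\tag{23}$$

This is the value conjectured in [12].

*Proof.* Up to an exchange of the parties, $V=B\,\mathrm{diag}(2d-1,1)\,B^T$, where
$$B=\begin{pmatrix}\sqrt\kappa&\sqrt{\kappa-1}\\\sqrt{\kappa-1}&\sqrt\kappa\end{pmatrix},\qquad B\Sigma B^T=\Sigma,\qquad d,\kappa\ge1.$$
Write $H=B\tilde HB^T$. The condition $\tilde H_{22}(1)\ge0$ forces the measure of $\tilde H$ to have only a $11$ entry, say $m$. Thus $\tilde H=\mathrm{diag}(h,1-t)$ with $h=2d-1+t-\int dm/(1+\lambda t)$. Setting $u=h/(1-t)$, we obtain
$$\ell(H)=\phi(\ln u),\qquad\phi(z)=\ln\big[\kappa^2+(\kappa-1)^2+2\kappa(\kappa-1)\cosh z\big].$$
The function $\phi$ is even and convex.

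By density we may assume that $m$ consists of finitely many atoms $m_\lambda$ with $\lambda\ne0$. Then
$$u(t)=-1+\frac{h(1)}{1-t}+\sum_\lambda\frac{m_\lambda/(1+\lambda)}{-1/\lambda-t}.$$
The numerators are nonnegative and add up to $2d$. So $u$ increases between its poles $x_i$, and its zeros $z_i$ interlace with them as $z_1<x_1<z_2<x_2<\cdots$. It follows that
$$u(t)=-\prod_i\frac{t-z_i}{t-x_i},\qquad\sum_i(x_i-z_i)=2d.$$
The set $Q=\bigcup_i(z_i,x_i)$ is where $u>0$. It has length $2d$ and contains $(-1,1)$. For $0<t<1$,
$$\ln\frac{u(t)}{u(-t)}=-\,\mathrm{p.v.}\!\int_Q\frac{2t\,dx}{x^2-t^2}\ \ge\ -\,\mathrm{p.v.}\!\int_{-d}^d\frac{2t\,dx}{x^2-t^2}=2\ln\frac{d+t}{d-t},\tag{24}$$
because the integrand decreases with $|x|$ outside $[-1,1]$. Evenness and convexity of $\phi$ now give
$$\phi(\ln u(t))+\phi(\ln u(-t))\ge2\phi\Big(\ln\frac{d+t}{d-t}\Big).$$

Equality holds for $u=(d+t)/(d-t)$. This choice is admissible, since it corresponds to $h=2d-1+t-2d(d-1)/(d-t)$. Hence
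$$E_{sq}(\rho)=\frac14\int_{-1}^1\ln\frac{(2\kappa-1)^2d^2-t^2}{d^2-t^2}\,dt.$$
Here $(2\kappa-1)d=\bar n_A+\bar n_B+1$ and $d=|\bar n_A-\bar n_B|+1$, so Eq. (2) gives Eq. (23). $\Box$

### 4.3 States with a given EPR variance

Let $\tau>0$, $|\tau-1|<\zeta<\tau+1$ and $k=(\tau-1)/(\tau+1)$. Define $y\in(0,\pi/2)$ by
$$y+k\arctan(k\cot y)=\frac{\pi\zeta}{2(1+\tau)}.\tag{25}$$
The left side has derivative $1-k^2/(\sin^2y+k^2\cos^2y)>0$ and runs from $|k|\pi/2$ to $\pi/2$. So $y$ exists, is unique, and depends continuously on $\zeta$. Put
$$\mathcal E(\tau,\zeta)=-\tfrac12\ln\big(\sin^2y+k^2\cos^2y\big).\tag{26}$$

With $v=(\sqrt\tau,-1)^T$, the EPR variance of a two-mode state is
$$\Delta_\tau=\mathrm{Var}(\sqrt\tau\,\hat x_A-\hat x_B)+\mathrm{Var}(\sqrt\tau\,\hat p_A+\hat p_B)=v^TVv.$$
Let $\rho_\nu$, for $\nu\ge1$, be the phase-invariant Gaussian state with
$$V_\nu=\begin{pmatrix}\nu&\sqrt{\tau(\nu^2-1)}\\\sqrt{\tau(\nu^2-1)}&\tau\nu+\zeta\end{pmatrix}.\tag{27}$$
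Its EPR variance tends to $\zeta$ as $\nu\to\infty$.

*Theorem 3.–* (a) Every two-mode state of finite energy, Gaussian or not, with $\Delta_\tau=\zeta$ satisfies $E_{sq}\ge\mathcal E(\tau,\zeta)$.

(b) The bound is sharp: $\lim_{\nu\to\infty}E_{sq}(\rho_\nu)=\mathcal E(\tau,\zeta)$.

We first describe the extremal function. Put $x=\arctan(k\cot y)$, $c=\cos x/\sin y$ and $s=\sqrt{c^2-1}$. Then $|x|+y<\pi/2$ and $\mathcal E(\tau,\zeta)=\ln c$, and
$$\tau=\frac{\cos(x-y)}{\cos(x+y)},\qquad s^2\cos^2x=c^2\cos(x+y)\cos(x-y).\tag{28}$$
For $|\varphi|<\pi/2$ let $f_\varphi(t)=(1+t)^{1/2+\varphi/\pi}(1-t)^{1/2-\varphi/\pi}$. Euler's beta integral gives
$$\int_{-1}^1\frac{d\lambda}{f_\varphi(\lambda)(1+\lambda t)}=\frac\pi{\cos\varphi}\,\frac{f_\varphi(t)}{1-t^2},\qquad|t|<1.\tag{29}$$
Define
$$H_*=\begin{pmatrix}cf_{x+y}&sf_x\\sf_x&cf_{x-y}\end{pmatrix}.\tag{30}$$
Since $f_{x+y}f_{x-y}=f_x^2$, we have $\ell(H_*(t))=2\ln c$ for all $|t|<1$. The next two lemmas show that $H_*$ is a limit of admissible functions and that it satisfies a first-order optimality condition.

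*Lemma 5.–* There are uniformly bounded functions $H_\epsilon\in\mathcal H(V'_\epsilon)$ such that, as $\epsilon\to0$,
$$H_\epsilon\to H_*\ \text{pointwise},\qquad v^TV'_\epsilon v\to\zeta,\qquad\tfrac14\int_{-1}^1\ell(H_\epsilon)\,dt\to\ln c.$$

*Proof.* By Eq. (29), $H_*(t)=\int_{-1}^1\frac{1-t^2}{1+\lambda t}W(\lambda)\,d\lambda$, where
$$W=\frac1\pi\begin{pmatrix}c\cos(x+y)/f_{x+y}&s\cos x/f_x\\s\cos x/f_x&c\cos(x-y)/f_{x-y}\end{pmatrix}.$$
By Eq. (28), $W(\lambda)$ is positive semidefinite of rank one, and $W(0)v=0$.

We need two moments of $W$. The substitution $\lambda=\tanh u$ gives
$$\mathrm{p.v.}\!\int_{-1}^1\frac{d\lambda}{\lambda f_\varphi(\lambda)}=\mathrm{p.v.}\!\int_{-\infty}^\infty\frac{e^{-2\varphi u/\pi}}{\sinh u}\,du=-\pi\tan\varphi .$$
Therefore
$$\Sigma_0:=-\,\mathrm{p.v.}\!\int\frac{W}\lambda\,d\lambda=\begin{pmatrix}c\sin(x+y)&s\sin x\\s\sin x&c\sin(x-y)\end{pmatrix}.$$
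Equation (28) and $c\sin y=\cos x$ give $\Sigma_0v=\Sigma v$. Hence $\Sigma=\Sigma_0+aW(0)$ for some real $a$.

Next, $v^TWv=\frac c\pi\cos(x-y)\,(f_{x+y}^{-1}+f_{x-y}^{-1}-2f_x^{-1})$ vanishes to second order at $0$. The same substitution and an integration by parts give
$$\int\frac{v^TWv}{\lambda^2}\,d\lambda=\frac{2c\cos(x-y)}\pi\big[(x+y)\tan(x+y)+(x-y)\tan(x-y)-2x\tan x\big].$$
The bracket equals $(y+kx)\sin2y/[\cos(x+y)\cos(x-y)]$, and $1+\tau=2\cos x\cos y/\cos(x+y)$. By Eq. (25),
$$\int\frac{v^TWv}{\lambda^2}\,d\lambda=\frac2\pi(1+\tau)(y+kx)=\zeta.\tag{31}$$

Let $I_\epsilon$ be $(-1,1)$ with the interval $(-\epsilon,e^a\epsilon)$ removed. Then $\Sigma_\epsilon:=-\int_{I_\epsilon}W\,d\lambda/\lambda$ tends to $\Sigma_0+aW(0)=\Sigma$. Define
$$H_\epsilon(t)=\int_{I_\epsilon}\frac{1-t^2}{1+\lambda t}\,W(\lambda)\,d\lambda+t(\Sigma-\Sigma_\epsilon)+\|\Sigma-\Sigma_\epsilon\|\,I\ \ge0 .$$
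The identity
$$\frac{1-t^2}{1+\lambda t}=\frac1{\lambda^2}-\frac t\lambda-\frac{1-\lambda^2}{\lambda^2(1+\lambda t)}$$
shows that $H_\epsilon\in\mathcal H(V_\epsilon')$ with $V'_\epsilon=\int_{I_\epsilon}W\,d\lambda/\lambda^2+\|\Sigma-\Sigma_\epsilon\|I$. Boundedness and the first limit are clear, and the second limit is Eq. (31).

For small $\epsilon$ we also have $H_\epsilon(t)\ge\frac12(1-t^2)\int_{|\lambda|>1/2}W\,d\lambda$. The last integral is positive definite because $W_{11}/W_{22}$ is not constant there. Dominated convergence gives the third limit. $\Box$

*Lemma 6.–* Let $K=H_*^{-1}-\mathrm{diag}(1/H_{*11},1/H_{*22})$ and $\mu=\pi s^2/[c\cos(x-y)]$. Then every $H\in\mathcal H(V)$ satisfies
$$\int_{-1}^1\mathrm{tr}\,KH\,dt\le\mu\,(v^TVv-\zeta).\tag{32}$$

*Proof.* Explicitly,
$$K=\begin{pmatrix}s^2/(cf_{x+y})&-s/f_x\\-s/f_x&s^2/(cf_{x-y})\end{pmatrix}.$$
Equation (29) evaluates $\hat K(\lambda)=\int K(t)\,dt/(1+\lambda t)$. Its diagonal entries are positive, and its determinant vanishes by Eq. (28). So $\hat K(\lambda)\ge0$, and the same formulas give $\hat K(0)=\mu vv^T$.

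Differentiating Eq. (29) at $0$ gives $\int t\,dt/f_\varphi(t)=-2\varphi/\cos\varphi$. Thus
$$\int t\,\mathrm{tr}\,K\Sigma\,dt=-\frac{2\mu}\pi\big[\tau(x+y)-(x-y)\big]=-\mu\zeta .$$
By Eq. (21), the left side of Eq. (32) equals $\mu v^TVv-\mu\zeta-\int\mathrm{tr}\,\hat K\,dM$, and the last integral is nonnegative. $\Box$

*Proof of Theorem 3.* (a) Squashed entanglement is additive, strongly superadditive, and continuous at bounded energy [6,7]. By the extremality theorem of [14], replacing a state by the Gaussian state with the same moments does not increase it. By Lemma 4, it remains to prove that $\int\ell(H)\,dt\ge4\ln c$ for $H\in\mathcal H(V)$ with $v^TVv=\zeta$.

Put $X=H_*^{-1/2}HH_*^{-1/2}$. Along the path $H_*^{1/2}X^uH_*^{1/2}$, the diagonal entries are log-convex in $u$ and the logarithm of the determinant is affine. So $\ell$ is convex along this path, and its tangent at $u=0$ gives
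$$\ell(H)\ge2\ln c-\mathrm{tr}\big[KH_*^{1/2}(\ln X)H_*^{1/2}\big].$$
Let $H^{(r)}=[(1-r)H_*^{-1}+rH^{-1}]^{-1}$. We have $\mathrm{tr}\,KH_*=0$ and
$$\ln X=\int_0^1\big[(1-r+rX^{-1})^{-1}-I\big]\frac{dr}r .$$
Therefore
$$\int_{-1}^1\ell(H)\,dt\ge4\ln c-\int_0^1\frac{dr}r\int_{-1}^1\mathrm{tr}\,KH^{(r)}\,dt.\tag{33}$$
The exchange of integrals is justified because $H_*^{1/2}KH_*^{1/2}$ has eigenvalues $\pm s/c$, and $\|\ln X(t)\|$ is integrable by Eqs. (6) and (30).

By Lemma 1(d), the harmonic mean of $H_\epsilon$ and $H$ with weight $r$ lies in $\mathcal H((1-r)V'_\epsilon+rV)$. Apply Lemma 6 to it and let $\epsilon\to0$. These means are uniformly bounded and $K$ is integrable, so $\int\mathrm{tr}\,KH^{(r)}dt\le0$. Equation (33) now proves (a).

(b) Part (a) and the continuity of $\mathcal E$ give the lower bound on the limit. For the upper bound, take $\zeta'$ slightly below $\zeta$ and apply Lemma 5 to the pair $(\tau,\zeta')$. For small $\epsilon$ we have $v^TV'_\epsilon v<\zeta$.

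With $z=(1,\sqrt\tau)^T$, which is orthogonal to $v$, Eq. (27) reads
$$V_\nu=\nu zz^T+\mathrm{diag}(0,\zeta)+O(1/\nu).$$
So $V_\nu\ge V'_\epsilon$ for large $\nu$. Adding the atom $V_\nu-V'_\epsilon$ at $\lambda=0$ shows that $H_\epsilon\in\mathcal H(V_\nu)$. By Lemma 4, $\limsup_\nu E_{sq}(\rho_\nu)\le\frac14\int\ell(H_\epsilon)\,dt$. Let $\epsilon\to0$ and then $\zeta'\to\zeta$. $\Box$

## 5 Squashed entanglement of Gaussian channels

We now pass from states to channels. Let $E_{sq}(\Phi,\chi)$ be the squashed entanglement between the output of $\Phi$ and a system purifying the input $\chi$. Let $E_{sq}(\Phi,\bar n)$ be its supremum over inputs with mean photon number at most $\bar n$ [8,10], and put $E_{sq}(\Phi)=\sup_{\bar n}E_{sq}(\Phi,\bar n)$.

The phase-insensitive channel $\Phi_{\tau,\zeta}$ scales the quadratures by $\sqrt\tau$ and acts as $\gamma\mapsto\tau\gamma+\zeta I$, with $\tau>0$ and $\zeta\ge|\tau-1|$. It is quantum-limited when $\zeta=|\tau-1|$.

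*Theorem 4.–* (a) For every finite-mode Gaussian channel and every finite-energy input, $E_{sq}(\Phi,\chi)\le E_{sq}(\Phi,\chi_G)$, where $\chi_G$ is the Gaussian state with the moments of $\chi$.

(b) For $\Phi_{\tau,\zeta}$, the thermal input with $\bar n$ photons attains $E_{sq}(\Phi_{\tau,\zeta},\bar n)$. In the quantum-limited case,
$$E_{sq}(\Phi,\bar n)=\begin{cases}g\big(\frac{(1+\tau)\bar n}2\big)-g\big(\frac{(1-\tau)\bar n}2\big),&\tau\le1,\\[4pt]g\big(\frac{(\tau+1)\bar n+\tau-1}2\big)-g\big(\frac{(\tau-1)(\bar n+1)}2\big),&\tau\ge1.\end{cases}\tag{34}$$

(c) $E_{sq}(\Phi_{\tau,\zeta})=\mathcal E(\tau,\zeta)$ for $|\tau-1|<\zeta<\tau+1$, and it vanishes for $\zeta\ge\tau+1$.

*Proof.* (a) Displacements act locally, so we may take $\chi$ centered. Choose a Gaussian isometric dilation of $\Phi$ with output $B$ and environment $P$. As in [8], (T1) gives
$$E_{sq}(\Phi,\chi)=\tfrac12\inf\,[S(B|E)+S(B|F)],\tag{35}$$
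where the infimum is over isometries from $P$ to $EF$.

For the input $\chi_G$, Theorem 1 restricts the infimum to Gaussian extensions. These arise from Gaussian isometries, because Gaussian purifications of a given state differ only by vacuum modes and a Gaussian unitary on the purifying side [23].

For a fixed Gaussian isometry, replacing $\chi$ by $\chi_G$ replaces the states of $BE$ and $BF$ by the Gaussian states with the same moments. Gaussian states maximize conditional entropy at fixed moments [24], so neither term in Eq. (35) decreases. Taking the infimum over Gaussian isometries proves (a).

(b) By Eq. (35), $E_{sq}(\Phi,\chi)$ is concave in $\chi$. For $\Phi_{\tau,\zeta}$ it is also invariant under phase rotations. Average $\chi$ over the four rotations by multiples of $\pi/2$ and apply (a). This shows that the thermal state of the same energy is at least as good as $\chi$.

Applied to mixtures of thermal states, the same argument shows that the thermal value is concave in $\bar n$. Being nonnegative on $[0,\infty)$, it is nondecreasing. The optimal output is therefore $\rho_\nu$ of Eq. (27) with $\nu=2\bar n+1$.

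In the quantum-limited case one mode purifies $\rho_\nu$, so Theorem 2 applies. Here $\bar n_A=\bar n$, while $\bar n_B=\tau\bar n$ for loss and $\bar n_B=\tau\bar n+\tau-1$ for amplification. This gives Eq. (34).

(c) The first claim follows from (b) and Theorem 3(b). Extra noise at the receiver cannot increase $E_{sq}$, and $\mathcal E\to0$ as $\zeta\to\tau+1$, which gives the second. $\Box$

*Remark:* As $\zeta\downarrow|\tau-1|$ we have $y\to0$, and Eq. (26) tends to $\ln\frac{1+\tau}{|1-\tau|}$, the value found in [12]. For the classical noise channel, $\tau=1$ and $\zeta=2\bar n_0$, so
$$E_{sq}=-\ln\sin\frac{\pi\bar n_0}2,\qquad0<\bar n_0\le1.\tag{36}$$
This is never below the relative-entropy bound $\bar n_0-1-\ln\bar n_0$ of [25]. To see it, note that the two agree at $\bar n_0=1$, and compare derivatives using $u\cot u\ge1-2u/\pi$ on $(0,\pi/2]$. So at unlimited energy no extension, Gaussian or not, can improve that bound on the two-way capacities of this channel.

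## 6 Conclusions

We have shown that non-Gaussian quantum side information gives no advantage in the entropy problems of Eq. (10) when the marginal is Gaussian. The squashed entanglement of every finite-mode Gaussian state is therefore given by Eq. (12), and that of every Gaussian channel under an energy constraint follows by optimizing over input covariance matrices. For phase-insensitive channels we have evaluated it at unlimited energy for all gains and noise levels, and at every energy in the quantum-limited case.

Gaussian optimality is proved as an equality of infima. We do not claim that finitely many auxiliary modes attain the value, and the function $H_*$ of Section 4.3 in fact has a continuous measure. For noisy channels at finite energy, our result is the minimum in Eq. (22), for which we have no closed form. The distillable entanglement of general Gaussian states, also raised in [1], is not determined here.
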